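\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\req}{\operatorname{req}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{The Locality of Vizing's Theorem: Optimal Dependence on $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Vizing's theorem, a simple graph of maximum degree $\Delta$ has a $(\Delta+1)$-edge-coloring. In the \textsf{LOCAL} model, finding one takes $\Omega(\log n)$ rounds deterministically and $\Omega(\log\log n)$ rounds with randomization, already for constant $\Delta\ge3$. The best upper bounds known for general graphs are $\poly(\Delta)\cdot\tilde O(\log^4 n)$ and $\poly(\Delta)\cdot\log^2 n$, respectively.

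We give two $(\Delta+1)$-edge-coloring algorithms whose dependence on $n$ matches the lower bounds. One is deterministic and takes $\poly(\Delta)\cdot\log n$ rounds. The other is randomized and takes $\poly(\Delta)\cdot\log\log n$ rounds. Both move the uncolored edges far apart and then color all of them at once, by a reduction to two independent transversal problems.
\end{abstract}

\section{Introduction}

\paragraph{Problem description} Let $G=(V,E)$ be a simple graph with $n$ vertices and maximum degree $\Delta$. A $k$-edge-coloring gives every edge one of $k$ colors so that edges with a common endpoint differ. Vizing \cite{Viz64} proved that $k=\Delta+1$ is always possible. We ask how far a vertex must look in order to compute its part of such a coloring.

This distance is the round complexity in the \textsf{LOCAL} model \cite{Lin92}. The vertices know $n$ and $\Delta$ and have distinct $O(\log n)$-bit identifiers. In each synchronous round, neighbors exchange messages of unlimited size. An event holds with high probability (w.h.p.) if it fails with probability at most $n^{-c}$, for any desired constant $c$.

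Chang et al.~\cite{CHLPU20} proved that even $2\Delta-2$ colors require $\Omega(\log_\Delta n)$ deterministic rounds and $\Omega(\log_\Delta\log n)$ randomized rounds. We group the known upper bounds by how close they come to these limits.

\paragraph{$\poly(\Delta,\log n)$ Threshold} Su and Vu \cite{SV19} reached $\Delta+2$ colors with a randomized $\poly(\Delta)\cdot\log^3n$-round algorithm, which cuts long alternating paths and spends an extra color on the cut edges. Bernshteyn \cite{Ber22} reached $\Delta+1$ colors deterministically using multi-step Vizing chains, and Christiansen \cite{Chr23} reduced the time to $\poly(\Delta)\cdot\tilde O(\log^6n)$. Bernshteyn and Dhawan \cite{BD25} obtained $\poly(\Delta)\cdot\tilde O(\log^5n)$ deterministic rounds and $\poly(\Delta)\cdot\log^2n$ randomized rounds. Brandt, Narayanan, and Nolin \cite{BNN26} matched the former bound with small messages. They also noted that derandomizing the latter gives $\poly(\Delta)\cdot\tilde O(\log^4n)$.

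\paragraph{$\log n$ Threshold} Bernshteyn and Dhawan asked whether $O(\log n)$ rounds suffice for constant $\Delta$, with or without randomization \cite[Question 1.9]{BD25}. Deterministically, this was known for $3\Delta/2$ colors \cite{BMNSU25}. Recently, Bourreau, Brandt, and Narayanan \cite{BBN26} colored \emph{bipartite} graphs with $\Delta+1$ colors in $f(\Delta)\log n$ deterministic rounds, where $f$ is superpolynomial. They posed the extension to general graphs and a polynomial $f$ as open problems.

\paragraph{$\log\log n$ Threshold} For constant $\Delta$, randomized algorithms reach $2\Delta-2$ colors in $O(\log\log n)$ rounds \cite{JMS25}, and $\Delta+\tilde O(\sqrt\Delta)$ colors in $\poly(\log\log n)$ rounds \cite{CHLPU20,Dav23}. We know of no earlier $o(\log n)$-round algorithm that uses $\Delta+O(1)$ colors for every constant $\Delta$, even in bipartite graphs.

\subsection{Our Results}

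We match both lower bounds up to a factor of $\poly(\Delta)$, in all graphs and with Vizing's number of colors. Table~\ref{tbl} compares the bounds.

\begin{theorem}\label{thm:det}
A $(\Delta+1)$-edge-coloring of any simple graph can be computed deterministically in $\poly(\Delta)\cdot\log n$ rounds.
\end{theorem}

\begin{theorem}\label{thm:rand}
A $(\Delta+1)$-edge-coloring of any simple graph can be computed w.h.p.\ in $\poly(\Delta)\cdot\log\log n$ rounds.
\end{theorem}

Thus, for every constant $\Delta\ge3$, the deterministic complexity is $\Theta(\log n)$ and the randomized complexity is $\Theta(\log\log n)$. This settles the questions from \cite{BD25,BBN26} mentioned above. Our exponent of $\Delta$ is very large and has not been optimized, so earlier algorithms remain faster once $\Delta$ exceeds a small power of $\log n$. We do not determine whether a polynomial dependence on $\Delta$ is necessary.

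\begin{table}[h]
\centering
\caption{Rounds needed for $(\Delta+1)$-edge-coloring. The lower bounds are from \cite{CHLPU20}.}\label{tbl}
\begin{tabular}{|c|l|l|l|}
\hline
 & Previous & New & Lower bound\\ \hline
\textsc{Deterministic} & $\poly(\Delta)\tilde O(\log^4n)$ \cite{BD25,BNN26} & $\poly(\Delta)\log n$ & $\Omega(\log_\Delta n)$\\
 & $f(\Delta)\log n$, bipartite \cite{BBN26} & & \\ \hline
\textsc{Randomized} & $\poly(\Delta)\log^2n$ \cite{BD25} & $\poly(\Delta)\log\log n$ & $\Omega(\log_\Delta\log n)$\\ \hline
\end{tabular}
\end{table}

Bernshteyn \cite{Ber23} proved that if a locally checkable problem on graphs of maximum degree $\Delta$ has a randomized $o(\log n)$-round algorithm, then it has measurable and Baire measurable solutions on all Borel graphs of that degree. Hence Theorem~\ref{thm:rand} recovers Greb\'ik's measurable Vizing theorem \cite{Gre23} and gives its analogue for Baire category. The analogue was known for bipartite graphs \cite{BW23}, and with $\Delta+2$ colors in general \cite{QW22}.

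\begin{corollary}
Every Borel graph of finite maximum degree $\Delta$ on a Polish space has a Baire measurable $(\Delta+1)$-edge-coloring.
\end{corollary}

\subsection{A High-Level Description of Our Method}

We start from multi-step Vizing chains \cite{DHZ19,GP20,Ber22,Chr23,BD25}. To color an edge, one builds a fan, which issues a \emph{request} to free a color at a vertex. The request is served by swapping an alternating path. If the path is long, one cuts it, and the cut edge issues a new request. Each request can be passed on in many ways, but can be received in only a few ways. The algorithms of \cite{Ber22,Chr23,BD25} follow chains for up to $\Theta(\log n)$ steps, color a fraction of the uncolored edges, and repeat. We avoid following a chain to its end, and we avoid multiplying these two costs.

\paragraph{Chains without Ends} Serving a request that nobody issued does no harm. So it suffices to find a family of non-interfering requests in which every long one is passed on to another member. As in sinkless orientation \cite{GS17}, the family may contain cycles, and it can be checked locally. When the uncolored edges are far apart, we find such a family in two steps. We first select well-separated requests, called hubs, and then connect each hub to another one. Both steps are independent transversal problems, which we solve in $O(\log n)$ sweeps by letting the parts evict one another at rising prices.

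\paragraph{Parking the Uncolored Edges} To separate the uncolored edges, we move them along chains of length $\poly(\Delta)$ until they find room to park. A height function guides them away from crowded regions. Every move changes the alternating paths and so damages this function. We record the damage as a debt, and show that the heights of the moving edges and the debt together decay geometrically.

With randomization, we first make the uncolored edges very rare. The same process then runs in small clusters and stops exponentially sooner.

\section{Notation and Vizing Chains}

Fix a sufficiently large absolute integer constant $C_0$, and put
\[
q=\Delta+1,\qquad D=C_0q^4,\qquad L=D^{20},\qquad \ell=2qL,\qquad R=200\ell,\qquad s=R^8 .
\]
All of these are $\poly(\Delta)$. We write $B(S,k)$ for the set of vertices within distance $k$ of $S$, so $|B(v,k)|\le q^k$. For a function $f$ on vertices, $f(S)=\sum_{v\in S}f(v)$.

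Partial colorings are always proper and use the colors $1,\dots,q$. Fix a partial coloring $\phi$, and let $m(v)$ be the smallest color missing at $v$. Every uncolored edge has a designated endpoint, its \emph{center}, which is initially the endpoint with the smaller identifier.

\subsection{Requests and Fans}

A \emph{request} is a pair $a=(v,\beta)$ consisting of a vertex $v$, its \emph{site}, and a color $\beta$. Put $\Pi(a)=\{m(v),\beta\}$. If $\beta$ is missing at $v$, let $P(a)$ be the trivial path consisting of $v$. Otherwise, let $P(a)$ be the component of $v$ in the subgraph with colors $\Pi(a)$, which is a path starting at $v$. The request is \emph{short} if $P(a)$ has at most $2\ell$ edges, and \emph{long} otherwise.

The \emph{footprint} of $a$ consists of $B(v,2)$ and the first $2\ell+1$ vertices of $P(a)$. Two requests \emph{touch} if their footprints intersect. Let $H$ be the graph on requests in which touching requests are adjacent.

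The following fan construction is a variant of those in \cite{GP20,Ber22}. It applies to an edge $yx_0$ of one of two kinds.
\begin{itemize}
\item The edge is uncolored and $y$ is its center. We put $\Pi=\emptyset$.
\item The edge is among the first $\ell$ edges of $P(a)$ for a long request $a$, and $y$ is its later endpoint. We put $\Pi=\Pi(a)$. Both colors of $\Pi$ are present at $y$.
\end{itemize}
For $i=0,1,\dots$, apply the first rule that fits.
\begin{enumerate}
\item[(a)] If $m(x_i)$ is missing at $y$, output $(x_i,m(x_i))$.
\item[(b)] If $m(x_i)\in\Pi$, output $(x_i,\phi(yx_0))$.
\item[(c)] If $m(x_i)=m(x_j)$ for some $j<i$, output $(x_j,m(y))$, unless $y$ is among the first $2\ell+1$ vertices of the path of this request. In that case output $(x_i,m(y))$.
\item[(d)] Otherwise, let $yx_{i+1}$ be the edge of color $m(x_i)$ and continue.
\end{enumerate}
The vertices $x_i$ are distinct, so the process stops. If the output has site $x_k$, its \emph{fan} consists of the edges $yx_0,\dots,yx_k$. The fan lies inside $B(x_k,2)$.

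For an uncolored edge $e$, we denote the output by $\req(e)$. For a long request $a$ with site $v$, consider the outputs of the first $\ell$ edges of $P(a)$, and discard those whose footprints meet $B(v,2)$. The first $L$ distinct outputs that remain are the \emph{children} of $a$. Each child comes with the first edge that produced it, called its \emph{cut edge}, and with the corresponding fan. Short requests have no children.

\begin{lemma}\label{lem:count}
The following hold for every partial coloring.
\begin{enumerate}
\item[(i)] A long request with site $v$ has exactly $L$ children. They touch it, their sites lie in $B(v,\ell+1)$, and they are determined by the coloring of $B(v,4\ell)$.
\item[(ii)] A request is a child of at most $D$ requests, and equals $\req(e)$ for at most $q^2$ edges $e$.
\item[(iii)] A request touches at most $DL$ requests, including itself.
\end{enumerate}
\end{lemma}

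\begin{proof}
A vertex lies on at most $2\binom q2\le q^2$ nontrivial paths $P(a)$, since the pair of colors and the starting end determine $a$. So it lies in at most $q^2+q^3\le2q^3$ footprints. A footprint has at most $q^2+2\ell+1\le5qL$ vertices, which gives (iii). The site of an output is adjacent to $y$, which gives (ii).

For the same reason, the $\ell$ edges yield at least $\ell/\Delta\ge2L$ distinct outputs. At most $q^2\cdot2q^3\le L$ of them are discarded. The vertex $y$ lies in the footprints of both parent and child. The rest of (i) is immediate.
\end{proof}

\subsection{Serving Many Requests at Once}

A \emph{plan} consists of a set $U$ of uncolored edges, a set $Q$ of requests, and a child $\sigma(a)$ of every long $a\in Q$. We put $\sigma(e)=\req(e)$ for $e\in U$, and let $Q^+$ be the union of $Q$ and the image of $\sigma$. The plan is \emph{valid} if $\sigma$ is injective and any two distinct touching requests in $Q^+$ have the form $a,\sigma(a)$. We allow $\sigma$ to have cycles, and we allow requests of $Q$ outside its image.

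\begin{lemma}\label{lem:plan}
A valid plan can be executed in $O(\ell)$ rounds, changing only edges inside the footprints of $Q^+$. Afterwards the uncolored edges are the previously uncolored edges outside $U$, together with one edge at the site of each request in $Q^+\setminus Q$.
\end{lemma}

\begin{proof}
For $a\in Q$, define the \emph{segment} $S(a)$ to be $P(a)$ if $a$ is short. If $a$ is long, it is the prefix of $P(a)$ ending with the cut edge of $\sigma(a)$. Consider a request $b=(z,\gamma)\in Q$ in the image of $\sigma$, with fan $yx_0,\dots,yx_k$ and $z=x_k$. We need two facts.

\emph{Fact 1: Suppose $b=\sigma(a)$ for a request $a$. Under rules (a) and (c), $\Pi(a)\cap\Pi(b)=\emptyset$. Under rule (b), $S(a)$ and $S(b)$ are vertex-disjoint.}

The first statement follows from the order of the rules, because both colors of $\Pi(a)$ are present at $y$. Under rule (b), $z$ misses a color of $\Pi(a)$ and is not the site of $a$. If $z$ is off $P(a)$, then so is all of $P(b)$. Otherwise $z$ is the far end of $P(a)$, and $P(b)$ is trivial or is $P(a)$ reversed. Then $S(a)$ and $S(b)$ lie in the first and the last $\ell+1$ vertices of $P(a)$, which has at least $2\ell+2$ vertices.

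\emph{Fact 2: $S(b)$ contains neither $y$ nor any $x_i$ with $i<k$ and $m(x_i)\in\Pi(b)$.}

Under rule (a), $S(b)$ is trivial. Under rule (b), we have $y\in S(a)$, so Fact 1 applies, and no earlier $m(x_i)$ lies in $\Pi(a)\supseteq\Pi(b)$. Under rule (c), the colors $m(x_i)$ with $i<k$ are distinct and differ from $m(y)$. If the first option is taken, they also differ from $m(z)$, and $y\notin S(b)$ by the test. If the second option is taken, the only vertices in question are $x_j$ and $y$. They are the two ends of one path with colors $\Pi(b)$. The vertex $z$ misses one of these colors, so it lies in a different component.

We now execute the plan in two steps.

\textbf{Step 1:} Uncolor the cut edges, and swap the two colors on the rest of each segment. One such operation keeps the coloring proper. It affects only its own two colors at its own vertices. For a request $(v,\beta)$ it makes $\beta$ missing at $v$, and it makes the color of the cut edge missing at the last vertex of the segment. By validity and Fact 1, segments that share a vertex use disjoint pairs of colors. So the operations do not interfere, and they yield a partial coloring $\psi$.

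\textbf{Step 2:} For every $b=(z,\gamma)$ in the image of $\sigma$, give each fan edge $yx_i$ with $i<k$ the color $m(x_i)$, where $m$ still refers to $\phi$. Give $yz$ the color $\gamma$ if $b\in Q$, and leave it uncolored otherwise.

The footprint of a child of $b$ avoids $B(z,2)$. By validity, the fans are therefore vertex-disjoint, and the only segments that can meet the fan of $b$ are $S(b)$ and, if $b=\sigma(a)$, the segment $S(a)$. So we may check each fan separately.

By Fact 2, the edges $yx_1,\dots,yx_k$ still have the colors $m(x_0),\dots,m(x_{k-1})$ in $\psi$, while $yx_0$ is uncolored. For $i<k$, the color $m(x_i)$ is still missing at $x_i$, by Fact 2 and because $m(x_i)\notin\Pi$. Finally, let $b\in Q$. Then $\gamma$ is missing at $z$ in $\psi$, by Step 1 and Fact 1. It is also missing at $y$, because $y\notin S(b)$ and $\gamma$ is either the color of the cut edge or a color outside $\Pi$ that $y$ missed in $\phi$. Hence the final coloring is proper.
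\end{proof}

\subsection{Safe Walks}

A \emph{walk} with $j$ steps is a sequence of requests $a_0,\dots,a_j$, each a child of the one before. By Lemma~\ref{lem:count}, at most $D^j$ such walks end at a given request. A walk is \emph{clean} if no two non-consecutive terms touch.

We define \emph{safe} walks with at most $s$ steps by backward induction. A walk is safe if it is clean and one of the following holds: it has $s$ steps, it ends at a short request, or at least $(1-1/D)L$ of its one-step extensions are safe. Safety can be decided in $\poly(\Delta)$ rounds.

\begin{lemma}\label{lem:safe}
Every walk with no steps is safe.
\end{lemma}

\begin{proof}
Given a walk $w=(a_0,\dots,a_j)$, continue it by uniformly random children $a_{j+1},a_{j+2},\dots$, stopping at a short request. Define
\[
\tau(w)=\sum_{k\ge1}(2D)^k\Pr\big[a_{j+k}\text{ exists and touches some }a_i\text{ with }i\le\min(j,\,j+k-2)\big].
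\]
The index $i=j$ contributes at most $\sum_{k\ge2}(2D)^k\,DL\,(D/L)^k\le1/(2D)$. In particular, $\tau(w)<1$ when $j=0$.

Suppose that $w$ is clean, $\tau(w)<1$, and $a_j$ is long. A uniformly random one-step extension $w'$ satisfies
\[
\E[\tau(w')]+\Pr[w'\text{ is not clean}]\le\frac{\tau(w)}{2D}+\frac1{2D}<\frac1D .
\]
By Markov's inequality, at least $(1-1/D)L$ extensions are clean and have $\tau<1$. Backward induction now shows that every clean walk with at most $s$ steps and $\tau<1$ is safe.
\end{proof}

The \emph{random safe walk} repeatedly takes a uniformly random safe extension, until it has $s$ steps or reaches a short request. By Lemma~\ref{lem:safe} it can start at any request. Each of its steps has probability at most $2/L$.

\section{Algorithm}

\subsection{The Framework}

Call a set $U$ of uncolored edges \emph{scattered} if $\dist_H(\req(e),\req(e'))\ge30$ for all distinct $e,e'\in U$. Touching requests have sites within distance $4\ell$. So uncolored edges at pairwise distance more than $R$ in $G$ are always scattered.

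Our algorithm starts from the empty coloring and has two parts. The first part produces a partial coloring whose uncolored edges are at pairwise distance more than $R$ (Section~\ref{sec:park}). The second part colors a scattered set (Section~\ref{sec:hubs}). We begin with the tool behind the second part.

\subsection{Selecting without Conflicts}

A \emph{selection instance} consists of disjoint finite sets of \emph{candidates}, called \emph{parts}. Each part carries a probability distribution $p$, and there is a symmetric \emph{conflict} relation between candidates of different parts. The \emph{load} of a candidate is the sum of $p$ over all candidates in conflict with it. A solution, or independent transversal, selects one candidate from each part with no two in conflict.

Two parts are neighbors if they contain conflicting candidates. We let $d\ge2$ bound the degree of this graph, and count rounds in it. Parts have $O(\log n)$-bit identifiers. The existence of independent transversals under conditions of this type is classical; see \cite{Hax01}. Our procedure is in the spirit of push--relabel algorithms \cite{GT88}.

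\begin{lemma}\label{lem:select}
If all loads are at most $1/32$ and every connected component has at most $N\ge2$ parts, then a solution can be found deterministically in $O(d^4\log N+\log^*n)$ rounds.
\end{lemma}

\begin{proof}
Each part $i$ is either empty or holds a candidate, and held candidates never conflict. It also has a price $h(i)$ and a debt $r(i)$. Initially all parts are empty, $h=1$, and $r=0$. Let $\cost(c)$ be the total price of the parts that hold candidates in conflict with $c$. We maintain
\begin{equation}\label{eq:price}
h(i)+r(i)\ \ge\ 4\sum_{c\in i}p(c)\cost(c).
\end{equation}
To \emph{charge} an amount $\delta$ through a candidate $c$, we take every $c'$ in conflict with $c$ and add $4\delta p(c')$ to the debt of its part. This creates a total debt of at most $\delta/8$. A \emph{visit} to $i$ does the following.
\begin{enumerate}
\item Let $\delta=r(i)$. Raise $h(i)$ by $\delta$ and set $r(i)=0$. If $i$ holds a candidate, charge $\delta$ through it.
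\item If $i$ is empty, let it hold a candidate $c$ of minimum cost. Empty the parts that hold candidates in conflict with $c$, and charge $h(i)$ through $c$.
\end{enumerate}
The charges cover every increase of the right side of \eqref{eq:price}, so \eqref{eq:price} is preserved.

Define the \emph{share} of $i$ to be $2r(i)$, plus $h(i)$ if $i$ is empty. Let $\Psi$ be the sum of the shares in a component. Step 1 lowers $\Psi$ by at least $\delta$. In step 2 we have $\cost(c)\le h(i)/4$ by \eqref{eq:price}, so $\Psi$ drops by at least $h(i)-h(i)/4-h(i)/4$. Thus a visit lowers $\Psi$ by at least half the share of the visited part.

Visits to other parts never decrease this share. Hence a sweep that visits every part once at least halves $\Psi$. Initially $\Psi\le N$, and no part is empty once $\Psi<1$.

Finally, color the square of the graph of parts with $O(d^4)$ colors in $O(\log^*n)$ rounds \cite{Lin92}. Parts of the same color can be visited simultaneously, so a sweep takes $O(d^4)$ rounds.
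\end{proof}

\subsection{Coloring Scattered Edges}\label{sec:hubs}

\begin{lemma}\label{lem:hubs}
Let $U$ be scattered. A partial coloring whose colored edges are exactly the currently colored edges together with $U$ can be computed in $\poly(\Delta)$ rounds plus the time to solve two selection instances. These have loads at most $3/D$, degree $d=D^{O(1)}$, and $nD^{O(1)}$ parts. Each of their rounds can be simulated in $\poly(\Delta)$ rounds of $G$.
\end{lemma}

\begin{proof}
Call the requests $\req(e)$ with $e\in U$ the \emph{roots}.

\paragraph{Selecting the hubs} The first instance has a part for every safe walk $(a_0,a_1,a_2)$. Continue this walk as a random safe walk until it has nine steps or reaches a short request. The outcomes, with their probabilities, are the candidates, and we call them \emph{routes}. If a route has nine steps, then $a_9$ is its \emph{head}. For a request $b$ and $2\le j\le9$, the routes with $a_j=b$ have total probability at most $D^j(2/L)^{j-2}$, summed over all parts.

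A request $b$ \emph{obstructs} a route if
\[
\dist_H(b,a_9)\le6\qquad\text{or}\qquad\dist_H(b,a_j)\le2\ \text{ for some }5\le j\le8,
\]
where terms that do not exist are ignored. Routes of different parts conflict if the head of one obstructs the other.

A ball of radius $k$ in $H$ has at most $(DL)^k$ elements. So a fixed request obstructs routes of total probability at most
\[
(DL)^6D^9(2/L)^7+4(DL)^2D^5(2/L)^3=O(D^{-5}).
\]
Conversely, a fixed route is obstructed by at most $5(DL)^6$ requests. The routes with these heads have total probability at most $5(DL)^6D^9(2/L)^7=O(D^{-5})$. Hence all loads are $O(D^{-5})$.

Delete the routes that are obstructed by roots. Such a root is within distance $13$ of $a_2$ in $H$, so at most one root affects each part. Each part therefore loses probability $O(D^{-5})$, and after renormalizing the loads are below $3/D$.

Solve this instance. The \emph{hubs} are the roots and the heads of the selected routes. By construction:
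\begin{enumerate}
\item[(H1)] The roots and the heads of the selected routes are all distinct, and are at pairwise distance at least $7$ in $H$.
\end{enumerate}

\paragraph{Connecting the hubs} The second instance has a part for every long hub $a_0$. Run the random safe walk from $a_0$ for two steps. If it stops after one step, the candidate is that walk. Otherwise, the candidate is the route selected for $(a_0,a_1,a_2)$. The terms $a_j$ with $1\le j\le8$ are the \emph{inner} requests of the candidate.
\begin{enumerate}
\item[(H2)] A hub within $H$-distance $2$ of an inner request $a_j$ of a candidate is the term $a_0$ or $a_9$ of that candidate.
\end{enumerate}
For $j\le4$ this follows from (H1). For $j\ge5$ it holds because the only hub that can obstruct a selected route is its own head.

Candidates of different parts conflict if an inner request of one touches an inner request of the other. We bound the load of a candidate $\pi$ according to the position $j$ of the touching request in the other candidate $\pi'$.

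\textbf{Case 1:} $2\le j\le8$. A candidate is determined by its first three terms. So for each $j$ there are at most $8DL\cdot D^j$ such $\pi'$, each of probability at most $4/L^2$. Their total probability is $O(D^9/L)$.

\textbf{Case 2:} $j=1$. The hub at which $\pi'$ starts is within $H$-distance $2$ of an inner request of $\pi$. By (H2), it is the head of $\pi$. The first step of $\pi'$ is then an extension of $\pi$ that is not clean. Since $\pi$ is safe, there are at most $L/D$ such steps, with total probability at most $2/D$.

So the loads are at most $3/D$. Solve this instance. Let $Q$ consist of the hubs and the inner requests of the selected candidates, and let $\sigma$ follow these candidates. Every long request in $Q$ has a successor, and $Q^+=Q$.

Distinct hubs do not touch, and neither do inner requests of different selected candidates. By (H2) and cleanness, every other touching pair is consecutive on a candidate. By (H1), different candidates have different heads, and no head is a root, so $\sigma$ is injective. The plan is valid, and Lemma~\ref{lem:plan} gives the required coloring.

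In both instances, neighboring parts start at requests within distance $O(1)$ in $H$. This gives the bounds on the degree and on the simulation.
\end{proof}

\subsection{Parking the Uncolored Edges}\label{sec:park}

Every uncolored edge is now either \emph{active} or \emph{parked}, and the parked edges are at pairwise distance more than $R$. Let $\chi(v)=1$ if $v$ is within distance $R+1$ of a parked edge, and $\chi(v)=0$ otherwise.

Every vertex has a \emph{height} $g(v)\ge0$ and a \emph{debt} $r(v)\ge0$. We evaluate a function at a request through its site, and at an uncolored edge through its center. The \emph{weight} of an active edge $e$ is $1+g(e)$. Initially all uncolored edges are active and $g=r=0$.

The current coloring defines a linear operator $A$ by
\[
(Af)(v)=\frac1{4\Delta}\sum_{u:\,uv\in E}f(u)\ +\ \frac4L\sum_{a\text{ with site }v}\ \sum_{b\text{ child of }a}f(b).
\]
The second term will make the height fall along random safe walks. The first term keeps the heights of nearby vertices comparable. By Lemma~\ref{lem:count}, each column of $A$ sums to at most $1/4+4qD/L\le1/2$. So for $f\ge0$ and $S\subseteq V$,
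\begin{equation}\label{eq:A}
(Af)(S)\le\tfrac12f(B(S,R)).
\end{equation}

The process runs in \emph{epochs} (Algorithm~\ref{alg:epoch}). With $\eta=2^{-s}$, it maintains the pointwise inequality
\begin{equation}\label{eq:inv}
g+r+\eta(1-2^{-t})\ \ge\ \chi+Ag,
\end{equation}
where $t$ is the number of completed epochs. To \emph{relax} is to replace $(g,r)$ by $(g+r,Ar)$. This preserves \eqref{eq:inv} and at least halves the total debt.

\begin{algorithm}[h]
\caption{Epoch number $t$}\label{alg:epoch}
\begin{algorithmic}[1]\small
\State Relax $s$ times. Declare all active edges to be \emph{waiting}.\label{ln:first}
\For{each of $K=R^{19}$ batches}
\State Choose non-conflicting cheap moves for some of the waiting edges, and execute them.
\For{each new uncolored edge, left at the last site $z$ of a move with $s$ steps}
\State Park it if $\chi(z)=0$ before this batch. Otherwise make it active, but not waiting, with center $z$.
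\EndFor
\State At each vertex $v$, add to $r(v)$ the increase, if any, of $(\chi+Ag)(v)$ during this batch.\label{ln:debt}
\EndFor
\State Relax $R^5$ times.\label{ln:second}
\State Replace $r$ by $\max(0,\,r-\eta2^{-t})$.\label{ln:forgive}
\end{algorithmic}
\end{algorithm}

\paragraph{Choosing the moves} For a waiting edge $e$, let $X^e_0,X^e_1,\dots$ be the random safe walk from $\req(e)$ in the current coloring. Its outcomes are the \emph{moves} of $e$. Functions are taken to be zero at terms that do not exist. By Lemma~\ref{lem:count}, every vertex $v$ satisfies
\begin{equation}\label{eq:mass}
\sum_e\Pr[X^e_j\text{ has site }v]\le q^3(2D/L)^j\le D4^{-j}.
\end{equation}
A move $(a_0,a_1,\dots)$ of $e$ is \emph{cheap} if each of $\sum_jg(a_j)$ and $(g+r)(a_s)$ is at most four times its expectation for $e$. By Markov's inequality, the cheap moves of $e$ have total probability at least $1/2$.

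Two distinct moves \emph{conflict} in any of three cases:
\begin{itemize}
\item they belong to the same edge;
\item a request of one touches a request of the other;
\item both have $s$ steps, and their last sites are within distance $R+2$.
\end{itemize}
Non-conflicting moves form a valid plan, in which $Q$ contains all their terms except those of index $s$. By Lemma~\ref{lem:plan}, executing it leaves one new uncolored edge for each move with $s$ steps. The third case keeps the newly parked edges at distance more than $R$ from each other. Line~\ref{ln:debt} restores \eqref{eq:inv}.

To choose the moves we use a form of the local rounding of Faour et al.~\cite{FGGKR23}. We postpone a short proof to the end of the section.

\begin{lemma}\label{lem:round}
Let $\Gamma$ be a graph with a proper $2^k$-coloring, vertex weights $w\ge0$, and vertex values $x\in[2^{-k},1]$. Suppose that the values in every neighborhood sum to at most $1/2$. Then in $\poly(k)$ deterministic rounds one can find an independent set whose weight in each component is at least a quarter of $\sum wx$ over that component.
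\end{lemma}

Let $\Gamma$ be the conflict graph of the cheap moves. Give a move the weight of its edge, and let its value be its probability divided by $R^{10}$. By \eqref{eq:mass}, the moves in conflict with a given move have total probability at most
\[
1+(s+1)\cdot DL\cdot2D+q^{R+2}D4^{-s}\le R^{10}/2 .
\]
So Lemma~\ref{lem:round} applies, and each batch removes at least a $1/(8R^{10})$ fraction of the waiting weight.

Put $\rho=R^{10}$. Before the first epoch, we label the edges of $G$ with $q^{O(\rho)}$ labels so that edges within distance $\rho$ differ. This takes $O(\rho\log^*n)$ rounds \cite{Lin92}. We color a move by the label of its edge and the list of indices of the children it takes. This is a proper coloring of $\Gamma$, and every move has probability at least $L^{-s}$. We may therefore take $k=\poly(\Delta)$, and an epoch takes $\poly(\Delta)$ rounds.

\paragraph{Analysis} A vertex is \emph{busy} if it has positive debt or is the center of an active edge. An epoch changes nothing at distance more than $3R^9$ from the vertices that are busy when it starts. The \emph{potential} of a vertex set $X$ is
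\[
\Phi(X)=\sum_{e\text{ active, with center in }X}(1+g(e))\ +\ 2\Delta\,r(X).
\]
We prove that it contracts, in a local form that Section~\ref{sec:rand} will need.

\begin{lemma}\label{lem:epoch}
At the start of an epoch, let $X$ be a set of busy vertices at distance more than $2\rho$ from all other busy vertices, and let $\Phi_0=\Phi(X)$. After Line~\ref{ln:second} of that epoch, $\Phi(B(X,\rho))\le\Phi_0/4$.
\end{lemma}

\begin{proof}
Every vertex considered below lies in $B(X,\rho)$, and the other busy vertices have no effect there. So we count only the edges and debts that stem from $X$. We write $\|r\|$ for their total debt.

Relaxing raises the active weight by at most $\Delta\|r\|$ and lowers the debt term by at least as much. So the potential is at most $\Phi_0$ after Line~\ref{ln:first}, and the total debt at that moment is some $r_0\le2^{-s}\Phi_0$. The function $g$ then stays fixed until Line~\ref{ln:second}. For this $g$, define
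\[
\omega(S)=|S|+g(S)+r_0 .
\]
Sum \eqref{eq:inv} over $S$ just after Line~\ref{ln:first}. This shows that the neighbors of $S$ have total height at most $4\Delta(g(S)+r_0+\eta|S|)$. Hence $\omega(B(S,1))\le4q\,\omega(S)$, and
\begin{equation}\label{eq:ball}
\omega(B(S,k))\le(4q)^k\omega(S).
\end{equation}
By \eqref{eq:A}, one batch adds at most
\begin{equation}\label{eq:newdebt}
(\chi+Ag)(Y)\le\omega(B(Y,R))
\end{equation}
to the debt of a set $Y$.

\textbf{Step 1: The walks descend.} Put $M=2^{R^4}\Phi_0$. Consider a batch at whose start
\begin{equation}\label{eq:hyp}
\|r\|\le2^{R^2}M,
\end{equation}
and let $W_j=\sum_e\E[g(X^e_j)]$. The set $S_0$ of centers of waiting edges has $\omega(S_0)\le\Phi_0$. For $j\le R^2$, the site of $X^e_j$ lies in $B(S_0,R^3)$. So \eqref{eq:mass} and \eqref{eq:ball} give
\[
W_j\le D(4q)^{R^3}\Phi_0\le M\qquad(j\le R^2).
\]
This bound does not involve the debt created by earlier batches, which is why the debt will not compound.

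For later steps we use the invariant. Given that $X^e_j$ has site $v$, the expectation of $g(X^e_{j+1})$ is at most $(Ag)(v)/2\le(g(v)+r(v)+\eta)/2$. There are at most $\Phi_0$ waiting edges, so \eqref{eq:mass} gives
\[
W_{j+1}\le\tfrac12\big(W_j+D4^{-j}\|r\|+\eta\Phi_0\big).
\]
Solving this recurrence from $j=R^2$ and using \eqref{eq:hyp}, we get for $R^2\le j\le s$ that
\begin{equation}\label{eq:W}
W_j\le2^{R^2-j}\big(M+2D4^{-R^2}\|r\|\big)+\eta\Phi_0\le3M\cdot2^{R^2-j}.
\end{equation}

\textbf{Step 2: The debt stays bounded.} Let $Z$ be the set of sites on the chosen moves. Then $|Z|\le(s+1)\Phi_0$. Since the moves are cheap, $g(Z)\le4\sum_jW_j\le12(s+1)M$. So $\omega(Z)\le14(s+1)M$.

By Lemmas~\ref{lem:count} and~\ref{lem:plan}, the batch changes $\chi+Ag$ only in $B(Z,2R)$. By \eqref{eq:ball} and \eqref{eq:newdebt}, it adds a debt of at most
\[
(4q)^{3R}\cdot14(s+1)M\le2^{R^2}M/(2K).
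\]
By induction, \eqref{eq:hyp} holds before and after each of the $K$ batches.

\textbf{Step 3: Little weight remains active.} Suppose that a move leaves an active edge with center $z$. Then $\chi(z)=1$, so \eqref{eq:inv} gives $(g+r)(z)\ge1/2$, with all values taken before the batch. The weight of this edge is therefore at most $3(g+r)(z)$. By cheapness, \eqref{eq:mass}, and \eqref{eq:W}, the edges made active in one batch have total weight at most
\[
12\big(W_s+D4^{-s}\|r\|\big)\le48M\cdot2^{R^2-s}.
\]
The edges still waiting after all batches have weight at most $(1-1/(8R^{10}))^K\Phi_0\le2^{-s}\Phi_0$. So the set $S_1$ of centers of active edges now satisfies
\[
\omega(S_1)\le48KM\cdot2^{R^2-s}+2\cdot2^{-s}\Phi_0\le2^{-s/2}\Phi_0 .
\]

\textbf{Step 4: Paying the debt.} After Line~\ref{ln:second}, the debt term of the potential is at most $2\Delta\cdot2^{-R^5}2^{R^2}M\le\Phi_0/8$. This line adds $\sum_{i<R^5}A^ir$ to $g$, where $r$ is the debt after the batches. By \eqref{eq:A}, \eqref{eq:newdebt}, and \eqref{eq:ball}, each $i<R^5$ satisfies
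\[
(A^ir)(S_1)\le r(B(S_1,R^6))\le r_0+K\,\omega(B(S_1,R^6+R))\le(K+1)(4q)^{2R^6}\omega(S_1).
\]
A vertex is the center of at most $\Delta$ edges. So the final active weight is at most $2^{R^7}\omega(S_1)\le\Phi_0/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Start from the empty coloring, for which $\Phi(V)=|E|$. Apply Lemma~\ref{lem:epoch} in each epoch to the set of all busy vertices. After $O(\log n)$ epochs we have $\Phi(V)<1$, so all uncolored edges are parked. They form a scattered set, and Lemmas~\ref{lem:hubs} and~\ref{lem:select} color them in $\poly(\Delta)\cdot\log n$ further rounds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Fix a component, and round the values down to powers of two. Put
\[
u(x)=\sum_aw(a)x(a),\qquad c(x)=\sum_{ab\in E(\Gamma)}\min(w(a),w(b))\,x(a)x(b),\qquad f_i=u-(1+i/k)\,c .
\]
Initially $c\le u/4$, so $f_k\ge u/2$ is at least the promised weight. For $i=k,\dots,1$, we change every value $2^{-i}$ to $0$ or $2^{1-i}$, so that the new vector $x'$ satisfies $f_{i-1}(x')\ge f_i(x)$. In the end $x$ is integral. Dropping a lighter endpoint of every edge in its support leaves an independent set of weight at least $f_0(x)$.

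Each step uses Kuhn's defective coloring \cite{Kuh09}. Take a prime $P\in[8k^2,16k^2]$, and identify the $2^k$ colors with distinct polynomials of degree less than $k$ over $\mathbb F_P$. Weight each edge by its term in $c(x)$. Each vertex picks the point of $\mathbb F_P$ that minimizes the weight of its edges to neighbors whose polynomials agree with its own at that point. Its \emph{class} is this point together with the value of its polynomial there. Distinct polynomials agree at fewer than $k$ points, so the edges inside classes have total weight at most $c(x)/(8k)$.

Omit the terms of these edges from $f_{i-1}$. What remains is affine in the values of any one class. So we can process the $P^2$ classes in turn, letting each vertex of value $2^{-i}$ take its better option, without decreasing this function. The omitted terms grow by a factor of at most four and have coefficient at most two. They cost at most $c(x)/k$, which proves $f_{i-1}(x')\ge f_i(x)$.
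\end{proof}

\section{A Faster Algorithm with Randomization}\label{sec:rand}

\paragraph{Algorithm outline} We first speed up Lemma~\ref{lem:select} by shattering \cite{Bec91,BEPS16}. We then color $\poly(\Delta)$ random scattered sets, after which uncolored edges are very rare. From such a coloring, the parking process needs only $\poly(\Delta)+O(\log\log n)$ epochs. One more scattered set completes the coloring.

\subsection{Making Uncolored Edges Rare}

\begin{lemma}\label{lem:fastselect}
There is an absolute constant $C_1$ such that every selection instance with $N=\poly(n)$ parts and loads at most $\epsilon=1/(C_1\log d)$ can be solved w.h.p.\ in $\poly(d)\cdot\log\log n$ rounds.
\end{lemma}

\begin{proof}
Every part draws $t=\lfloor1/(6\epsilon)\rfloor$ independent samples. Fix a part $i$. For each sample of another part, take the total probability of the candidates of $i$ in conflict with it, and let $Y_i$ be the sum of these numbers. The summands are independent and lie in $[0,\epsilon]$. By the symmetry of conflicts, $\E[Y_i]\le t\epsilon$. Hence $\E[e^{Y_i/\epsilon}]\le e^{2t}$, and $\Pr[Y_i>1/2]\le e^{-t}$.

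Call $i$ \emph{bad} if $Y_i>1/2$, or if each of its samples conflicts with a sample of another part. Since $Y_i$ does not depend on the samples of $i$, this has probability at most $e^{-t}+2^{-t}$.

Let $J$ consist of the bad parts and their neighbors. Every part outside $J$ selects a sample that conflicts with no other sample. The parts in $J$ delete their candidates that conflict with these selections. A bad part loses nothing, and any other part loses probability at most $1/2$. After renormalizing, the instance on $J$ has loads at most $2\epsilon\le1/32$.

The event $i\in J$ depends only on samples within distance $2$ of $i$, and has probability at most $d^{-20}$ when $C_1$ is large. A component of $J$ with $k(d+1)^4$ parts contains $k$ parts that are at pairwise distance at least $5$ and are connected in the fifth power of the graph. There are at most $N(4(d+1)^5)^k\le Nd^{10k}$ such sets, and each lies in $J$ with probability at most $d^{-20k}$. So w.h.p.\ all components of $J$ have $O(d^4\log n)$ parts, and Lemma~\ref{lem:select} finishes in the stated time.
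\end{proof}

Since $C_0$ is large, Lemma~\ref{lem:fastselect} applies to both instances of Lemma~\ref{lem:hubs}. So a scattered set can be colored in $\poly(\Delta)\cdot\log\log n$ rounds w.h.p. In the analysis below we let every call run to completion. This agrees w.h.p.\ with the execution in which each call has a fixed time limit.

\begin{lemma}\label{lem:rare}
By coloring $\poly(\Delta)$ scattered sets, one can obtain a random partial coloring in which every fixed set $I$ of edges is entirely uncolored with probability at most $2^{-R^{29}|I|}$.
\end{lemma}

\begin{proof}
Call two uncolored edges \emph{rivals} if their requests are at distance less than $30$ in the current graph $H$. Each edge has fewer than $C=q^2(DL)^{29}$ rivals. Mark the uncolored edges independently with probability $1/C$. The marked edges without marked rivals form a scattered set, which we color by Lemma~\ref{lem:hubs}. No edge becomes uncolored.

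Each uncolored edge is chosen with probability at least $1/(3C)$. These events are independent for edges at pairwise distance at least $3$ in the graph of rivals. If $I$ is entirely uncolored, it contains at least $|I|/C^2$ such edges. So, whatever the history, $I$ stays entirely uncolored with probability at most $\exp(-|I|/(3C^3))$. It suffices to repeat this $3C^3R^{29}$ times.
\end{proof}

\subsection{Parking Rare Edges}

During the parking process, clusters of busy vertices grow and may run into each other. However, a cluster that is still busy at a late time must contain exponentially many of the original edges. So late merges are rare, and the long paths that they use are short on average per edge.

\begin{lemma}\label{lem:fastpark}
Start the process of Section~\ref{sec:park} from the coloring of Lemma~\ref{lem:rare}. Then w.h.p.\ no vertex is busy after $s+\log_2\log_2n+O(1)$ epochs.
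\end{lemma}

\begin{proof}
Define $c_0=1$ and $c_{t+1}=c_t+(2t+2)\rho\min(1,2^{s-t})$. Then $c_t=O(\rho s^2)$, so $c_t\le R^{27}$ for all $t$.

We claim that after $t$ epochs the busy vertices can be partitioned into nonempty \emph{groups} as follows. Each group $X$ has a nonempty set $I(X)$ of initially uncolored edges, and these sets are disjoint. It also has a connected vertex set $T(X)$ that contains the initial centers of $I(X)$. Moreover,
\[
X\subseteq B(T(X),t\rho),\qquad \Phi(X)\le4^{-t}|I(X)|,\qquad |I(X)|\ge2^{t-s},\qquad |T(X)|\le c_t|I(X)| .
\]
For $t=0$, each center is a group, with the edges centered there.

For the inductive step, merge groups within distance $2\rho$ of each other for as long as possible, taking unions of their sets $I$. Suppose that $k$ groups merge into one group $X$. Then $k\le|I(X)|\min(1,2^{s-t})$. Their sets $T$ can be joined by $k-1$ paths of length at most $(2t+2)\rho$, so $|T(X)|\le c_{t+1}|I(X)|$.

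Run epoch $t+1$. Replace each group $X$ by the busy vertices of $B(X,\rho)$, and discard the group if there are none. By Lemma~\ref{lem:epoch}, its potential before Line~\ref{ln:forgive} is at most $4^{-(t+1)}|I(X)|$. If the group survives, then at that moment it had an active edge or a debt larger than $\eta2^{-(t+1)}$. Hence $|I(X)|\ge\eta2^{t+1}=2^{t+1-s}$, which proves the claim.

So if some vertex is busy after $t$ epochs, there are $k\ge2^{t-s}$ initially uncolored edges whose centers lie in a connected set of at most $R^{27}k$ vertices. Such a set is traversed by a walk in $G$ of length at most $2R^{27}k$. The number of possible sets of $k$ edges is therefore at most
\[
n\cdot q^{2R^{27}k}\cdot2^{\Delta R^{27}k}\le n\,2^{R^{28}k}.
\]
By Lemma~\ref{lem:rare} and a union bound, some vertex is busy with probability at most $n\sum_{k\ge2^{t-s}}2^{-k}$. This is at most $n^{-c}$ for $t=s+\log_2\log_2n+O(1)$.
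\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
Compute the coloring of Lemma~\ref{lem:rare}, and park its uncolored edges by Lemma~\ref{lem:fastpark}. The parked edges are scattered, so Lemma~\ref{lem:hubs} completes the coloring. In total we make $\poly(\Delta)$ calls to Lemma~\ref{lem:fastselect} and run $\poly(\Delta)+O(\log\log n)$ epochs. Together with the initial labeling of the edges, this takes $\poly(\Delta)\cdot\log\log n$ rounds.
\end{proof}

\begin{thebibliography}{BMNSU25}\small

\bibitem[BBN26]{BBN26} Y.~Bourreau, S.~Brandt, and A.~Narayanan. Fast distributed $(\Delta+1)$-edge coloring in bipartite graphs. arXiv:2610.22690, 2026.

\bibitem[BD25]{BD25} A.~Bernshteyn and A.~Dhawan. Fast algorithms for Vizing's theorem on bounded degree graphs. \emph{J. Combin. Theory Ser. B}, 2025.

\bibitem[Bec91]{Bec91} J.~Beck. An algorithmic approach to the Lov\'asz local lemma. \emph{Random Structures Algorithms}, 1991.

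\bibitem[BEPS16]{BEPS16} L.~Barenboim, M.~Elkin, S.~Pettie, and J.~Schneider. The locality of distributed symmetry breaking. \emph{J. ACM}, 2016.

\bibitem[Ber22]{Ber22} A.~Bernshteyn. A fast distributed algorithm for $(\Delta+1)$-edge-coloring. \emph{J. Combin. Theory Ser. B}, 2022.

\bibitem[Ber23]{Ber23} A.~Bernshteyn. Distributed algorithms, the Lov\'asz Local Lemma, and descriptive combinatorics. \emph{Invent. Math.}, 2023.

\bibitem[BMNSU25]{BMNSU25} S.~Brandt, Y.~Maus, A.~Narayanan, F.~Schager, and J.~Uitto. On the locality of Hall's theorem. In \emph{SODA}, 2025.

\bibitem[BNN26]{BNN26} S.~Brandt, A.~Narayanan, and A.~Nolin. A fast deterministic algorithm for $(\Delta+1)$-edge coloring in CONGEST. arXiv:2608.19184, 2026.

\bibitem[BW23]{BW23} M.~Bowen and F.~Weilacher. Definable K\H{o}nig theorems. \emph{Proc. Amer. Math. Soc.}, 2023.

\bibitem[CHLPU20]{CHLPU20} Y.-J.~Chang, Q.~He, W.~Li, S.~Pettie, and J.~Uitto. Distributed edge coloring and a special case of the constructive Lov\'asz local lemma. \emph{ACM Trans. Algorithms}, 2020.

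\bibitem[Chr23]{Chr23} A.~B.~G.~Christiansen. The power of multi-step Vizing chains. In \emph{STOC}, 2023.

\bibitem[Dav23]{Dav23} P.~Davies. Improved distributed algorithms for the Lov\'asz local lemma and edge coloring. In \emph{SODA}, 2023.

\bibitem[DHZ19]{DHZ19} R.~Duan, H.~He, and T.~Zhang. Dynamic edge coloring with improved approximation. In \emph{SODA}, 2019.

\bibitem[FGGKR23]{FGGKR23} S.~Faour, M.~Ghaffari, C.~Grunau, F.~Kuhn, and V.~Rozho\v{n}. Local distributed rounding: Generalized to MIS, matching, set cover, and beyond. In \emph{SODA}, 2023.

\bibitem[GP20]{GP20} J.~Greb\'ik and O.~Pikhurko. Measurable versions of Vizing's theorem. \emph{Adv. Math.}, 2020.

\bibitem[Gre23]{Gre23} J.~Greb\'ik. Measurable Vizing's theorem. arXiv:2303.16440, 2023.

\bibitem[GS17]{GS17} M.~Ghaffari and H.-H.~Su. Distributed degree splitting, edge coloring, and orientations. In \emph{SODA}, 2017.

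\bibitem[GT88]{GT88} A.~V.~Goldberg and R.~E.~Tarjan. A new approach to the maximum-flow problem. \emph{J. ACM}, 1988.

\bibitem[Hax01]{Hax01} P.~E.~Haxell. A note on vertex list colouring. \emph{Combin. Probab. Comput.}, 2001.

\bibitem[JMS25]{JMS25} M.~Jakob, Y.~Maus, and F.~Schager. Towards optimal distributed edge coloring with fewer colors. In \emph{DISC}, 2025.

\bibitem[Kuh09]{Kuh09} F.~Kuhn. Weak graph colorings: distributed algorithms and applications. In \emph{SPAA}, 2009.

\bibitem[Lin92]{Lin92} N.~Linial. Locality in distributed graph algorithms. \emph{SIAM J. Comput.}, 1992.

\bibitem[QW22]{QW22} L.~Qian and F.~Weilacher. Descriptive combinatorics, computable combinatorics, and ASI algorithms. Preprint, 2022.

\bibitem[SV19]{SV19} H.-H.~Su and H.~T.~Vu. Towards the locality of Vizing's theorem. In \emph{STOC}, 2019.

\bibitem[Viz64]{Viz64} V.~G.~Vizing. On an estimate of the chromatic class of a $p$-graph. \emph{Diskret. Analiz}, 1964.

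\end{thebibliography}

\end{document}
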